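\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{On the density of rational points for anticanonical pencils of K3 surfaces}
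\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic zero, and let $S$ be a non-isotrivial K3 surface over $k(t)$ which is the generic member of an anticanonical pencil on a normal projective 3-fold. We prove that $S(k(t))$ is Zariski dense, and in fact not thin. For $k=\CC$, the corresponding sections are dense in the classical topology. Thus the potential density conjecture holds for every anticanonical pencil of K3 surfaces, whatever its Picard rank. Hassett and Tschinkel had proved Zariski density for very general complex pencils of degree at most 18.
\end{abstract}

\maketitle

\section{Introduction}

For K3 surfaces over function fields, Campana's conjectures \cite{Ca04} and the analogue of a conjecture of Corvaja and Zannier \cite{CZ17} predict the following.

\begin{conjecture}\label{conj}
Let $K$ be the function field of a curve over an algebraically closed field of characteristic zero, and let $S$ be a K3 surface over $K$. There is a finite extension $K'/K$ such that
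\begin{enumerate}
\item $S(K')$ is Zariski dense; and
\item $S(K')$ is not thin (see Definition \ref{def:thin}).
\end{enumerate}
\end{conjecture}

The usual sources of rational points are elliptic fibrations and infinite automorphism groups \cite{BT00}. The proofs of non-thinness in \cite{CZ17} and \cite{GM23} also rest on elliptic fibrations. A K3 surface of geometric Picard rank one has neither structure.

Hassett and Tschinkel \cite{HT08} proved (1) for the generic member of a \emph{very general} complex pencil of K3 surfaces of degree $2g-2$, where $2\le g\le 10$. They require the pencil to meet infinitely many Noether--Lefschetz divisors transversally, and they arrange this by a Baire category argument. As they point out (\cite{HT08}, Introduction and Remark 11), this does not reach pencils defined over $\overline{\QQ}$. It also leaves open whether a given pencil, say of quartic surfaces, has a dense set of sections.

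In this paper we prove (1) for all anticanonical pencils, and we prove both (1) and (2), with $K'=K$, for all non-isotrivial ones. From now on $k$ is algebraically closed of characteristic zero and $K=k(t)=k(\PP^1)$.

\begin{definition}\label{def:thin}
A subset of $S(K)$ is \emph{thin} if it is contained in a finite union
\[
W(K)\cup\pi_1(S_1(K))\cup\dots\cup\pi_r(S_r(K)),
\]
where $W\subsetneq S$ is closed, each $S_i$ is a normal, geometrically integral surface, and each $\pi_i\colon S_i\to S$ is finite of degree at least two (cf. \cite{Se08}, \S3.1).
\end{definition}

\begin{definition}
A K3 surface over $K$ is \emph{isotrivial} if it becomes constant over a finite extension of $K$, or equivalently if its Kodaira--Spencer class vanishes.
\end{definition}

\begin{definition}\label{def:height}
A K3 surface over $K$ has \emph{height one} if it is the generic fiber of a morphism $f\colon Y\to\PP^1$, where $Y$ is a projective 3-fold with terminal singularities and $K_Y\sim -F$ for a fiber $F$ of $f$.
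\end{definition}

\begin{remark}
The name refers to the Hodge bundle $f_*\omega_{Y/\PP^1}\cong\OO(1)$. Its degree is the smallest possible for a non-isotrivial family.
\end{remark}

We identify $S(K)$ with the set of sections of $f$. Our results are the following.

\begin{theorem}\label{thm:main}
Let $S$ be a non-isotrivial K3 surface of height one over $K$.
\begin{enumerate}
\item The set $S(K)$ is not thin. In particular, it is Zariski dense.
\item Suppose that $k=\CC$ and that $\mathcal T\subset S(K)$ is thin. Then the union of the sections in $S(K)\setminus\mathcal T$ is dense in $Y(\CC)$ for the classical topology.
\end{enumerate}
\end{theorem}

The existence of a rational point is part of the conclusion. The height condition is easy to verify:

\begin{proposition}\label{prop:criteria}
A non-isotrivial K3 surface $S$ over $K$ has height one in each of the following cases.
\begin{enumerate}
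\item $S$ is birational to the generic member of a pencil of divisors $D$, without fixed part, on a normal projective 3-fold $X$, and $(K_X+D)\cdot A^2\le0$ for some ample divisor $A$. This includes the case $D\sim-K_X$.
\item A relative minimal model of $S$ over $\PP^1$ is uniruled and has no multiple fibers.
\end{enumerate}
\end{proposition}

An isotrivial surface acquires a dense set of constant points over a finite extension. We therefore obtain:

\begin{corollary}\label{cor}
Let $S$ be a K3 surface over $K$ which is birational to the generic member of an anticanonical pencil without fixed part on a normal projective 3-fold. Then Conjecture \ref{conj} (1) holds for $S$. If $S$ is not isotrivial, both parts hold with $K'=K$.
\end{corollary}

We do not prove Conjecture \ref{conj} for K3 surfaces of larger height; see Remark \ref{rem:limits}.

The basic construction is that of Hassett and Tschinkel: attach a rational curve in a fiber to a section, and smooth the union. They use smooth rational curves with normal bundle $\OO(-1)^{\oplus2}$, which is why they need transversality. We start from sections of minimal degree and replace the normal bundle computation by a dimension count, in the style of \cite{BHT11} and \cite{CGL22}. This lets us attach singular rational curves, provided that their classes do not remain algebraic on nearby fibers. We find enough such curves on special fibers of $f$, which have elliptic fibrations even when $S$ has none.

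Section \ref{sec:proof} contains the proof of Theorem \ref{thm:main}. In Section \ref{sec:examples} we prove Proposition \ref{prop:criteria} and give examples, including surfaces of geometric Picard rank one over $\overline{\QQ}(t)$.

\section{Proof of main theorem}\label{sec:proof}

Until the last proof of this section we take $k=\CC$. Let $f\colon Y\to\PP^1$ be as in Definition \ref{def:height}, with non-isotrivial generic fiber $S$. Since $Y$ is terminal and $K_Y$ is Cartier, $Y$ has isolated hypersurface singularities (\cite{KM98}, Corollary 5.38). Fix an ample divisor $H$ on $Y$ and a dense Zariski open set $U\subset\PP^1$ over which $f$ is smooth.

A \emph{rational curve} is an integral curve with normalization $\PP^1$. An elliptic fibration need not have a section. We often use that a complex K3 surface is not uniruled. In particular, it contains only finitely many rational curves of bounded degree.

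\begin{definition}
For $b\in U$, let $N_b\subset\NS(Y_b)$ be the group of classes whose parallel transport is of type $(1,1)$ on all fibers near $Y_b$.
\end{definition}

The sublattice $N_b$ is primitive. It contains the restriction of every divisor on $f^{-1}(U)$, and in particular the class $h=H|_{Y_b}$.

Besides standard facts from Mori theory, deformation theory and Hodge theory, we use the following three theorems.

\begin{theorem}[Chen--Gounelas--Liedtke, \cite{CGL22}, Theorem A]\label{thm:CGL}
Every complex projective K3 surface contains infinitely many rational curves.
\end{theorem}

\begin{theorem}[Nikulin, \cite{Ni14}, \S4]\label{thm:Nikulin}
There is a finite set $\mathcal N$ of lattices with the following property. Let $X$ be a complex projective K3 surface of Picard rank at least three, with $\NS(X)$ not isometric to a member of $\mathcal N$. Then every nonzero class in $\NS(X)$ has infinite orbit under $\Aut(X)$.
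\end{theorem}

Nikulin states this finiteness for the group of isometries of $\NS(X)$ preserving the nef cone. The image of $\Aut(X)$ has finite index in that group, by the Torelli theorem.

\begin{theorem}[Manin, Grauert; see \cite{Gr65}, \cite{Sa66}]\label{thm:Mordell}
Let $L$ be the function field of a complex curve. Let $C$ be a smooth, projective, geometrically connected curve of genus at least two over $L$. If $C(L)$ is infinite, then $C$ is isomorphic over $L$ to $C_0\otimes_\CC L$ for a complex curve $C_0$.
\end{theorem}

The proof has three steps. We first construct a complete family of sections (Propositions \ref{prop:exist} and \ref{prop:minimal}). Next we show that a rational curve in $Y_b$ which meets this family, and whose class is not in $N_b$, lies in a limit of sections (Proposition \ref{prop:smooth}). Finally we find a dense supply of such curves which do not lift to given covers (Propositions \ref{prop:fibers} and \ref{prop:curves}).

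The next proof starts from an observation of Li (\cite{Li23}, \S2), made there for smooth $Y$: a $K_Y$-negative extremal contraction has fibers of dimension at most one. The double cover in the second half also appears in \cite{Li23}.

\begin{proposition}\label{prop:exist}
The fibration $f$ has a section.
\end{proposition}

\begin{proof}
Since $K_Y\sim-F$ is not nef, there is a contraction $\phi\colon Y\to Z$ of a $K_Y$-negative extremal ray. Every contracted curve has positive degree on $F$, so $(\phi,f)\colon Y\to Z\times\PP^1$ is finite. Hence the fibers of $\phi$ have dimension at most one, and $\dim Z\ge2$.

Suppose that $\phi$ is birational, and let $\ell$ be an integral contracted curve. We have $R^1\phi_*\OO_Y=0$ by Kawamata--Viehweg vanishing, and $R^1\phi_*\omega_Y=0$ by Grauert--Riemenschneider vanishing. Since $R^2\phi_*$ vanishes on coherent sheaves, it follows that
\[
H^1(\ell,\OO_\ell)=H^1(\ell,\omega_Y|_\ell)=0.
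\]
So $\ell\cong\PP^1$ and $K_Y\cdot\ell\ge-1$. Thus $F\cdot\ell=1$, and $\ell$ is a section.

Suppose that $Z$ is a surface, with smooth locus $Z^0$. A general fiber of $\phi$ is a smooth rational curve of anticanonical degree two, so $(\phi,f)$ has degree two. It is flat over $Z^0\times\PP^1$, because $Y$ is Cohen--Macaulay. There it is given by an equation
\[
y^2=a_0u^2+a_1uv+a_2v^2,\qquad a_j\in H^0(Z^0,\mathcal L^{2}),
\]
where $\mathcal L$ is a line bundle on $Z^0$ and $u,v$ are coordinates on $\PP^1$. If $a_1^2-4a_0a_2$ vanishes at $z\in Z^0$, then the fiber over $z$ has the form $y^2=\lambda(u,v)^2$, with $\lambda$ linear or zero. In that case $y=\lambda(u,v)$ is a section.

Otherwise $\mathcal L^4$ is trivial. As $Z$ is normal and projective, $H^0(Z^0,\OO)=\CC$. So nonzero sections of $\mathcal L^2$ vanish nowhere, and any two are proportional. The equation becomes $y^2=a\,Q(u,v)$, where $Q$ has constant coefficients. Then $S$ is isotrivial, contrary to our assumption.
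\end{proof}

Let $d_0$ be the least $H$-degree of a section. Let $M$ be the scheme of sections of degree $d_0$, which is of finite type, and let $\ev_b\colon M\to Y_b$ be evaluation at $b$.

\begin{proposition}\label{prop:minimal}
The scheme $M$ is proper and has positive dimension. If $T\to M$ is a nonconstant morphism from a smooth connected projective curve, then $(\ev_b)_*[T]$ is a nonzero effective class in $N_b$ for every $b\in U$.
\end{proposition}

\begin{proof}
Take a point of $M$ over the fraction field of a discrete valuation ring $V$, and let $\Gamma\subset Y_V$ be the closure of the corresponding section. The cycle of the special fiber of $\Gamma$ has $F$-degree one, so it is a section plus an effective vertical cycle. The vertical cycle is zero by the minimality of $d_0$. Hence $\Gamma\to\PP^1_V$ is finite and birational, and so an isomorphism. This proves properness.

Let $\sigma\in M$. The 3-fold $Y$ is a local complete intersection, and $\sigma$ meets its smooth locus. By \cite{Ko96}, Theorem II.1.3,
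\[
\dim_{[\sigma]}\Hom(\PP^1,Y)\ge-K_Y\cdot\sigma+3=4.
\]
A deformation of the map $\sigma$ has $F$-degree one, so it is a reparametrization of a member of $M$. Thus $\dim M\ge1$.

Finally, consider the morphism $T\times\PP^1\to Y$. The degree of $H$ on $T\times\{b\}$ does not depend on $b$. It is positive, since $T\to M$ is nonconstant. The classes $(\ev_b)_*[T]$ are algebraic and form a flat family over $U$, so they lie in $N_b$.
\end{proof}

Fix one such curve $T\to M$, and put $\gamma_b=(\ev_b)_*[T]$.

\begin{proposition}\label{prop:smooth}
Let $b\in U$, and let $R\subset Y_b$ be a rational curve with $[R]\notin N_b$ and $R\cdot\gamma_b>0$. Then there are a smooth connected pointed curve $(D,0)$ and an algebraic family of sections $\sigma_s$, $s\in D\setminus\{0\}$, with the following properties.
\begin{enumerate}
\item Every classical open subset of $Y$ which meets $R$ meets $\sigma_s$ for all $s\ne0$ sufficiently close to $0$.
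\item Let $Y'\to Y$ be finite. If $\sigma_s$ lifts to $Y'$ for infinitely many $s$, then the normalization $\widetilde R\to Y$ lifts to $Y'$.
\end{enumerate}
\end{proposition}

\begin{proof}
The set $\ev_b^{-1}(R)\subset M$ is nonempty, because $R\cdot\gamma_b>0$. It is also finite. Otherwise it would contain a complete curve, and Proposition \ref{prop:minimal} would put a positive multiple of $[R]$ in $N_b$.

Choose $\sigma\in\ev_b^{-1}(R)$. Form a nodal curve $C=C_0\cup C_1$ by gluing the point $b$ of $C_0=\PP^1$ to a point of $C_1=\widetilde R$ over $\sigma(b)$. Let $g\colon C\to Y$ be the resulting map. We claim that
\begin{equation}\label{eq:upper}
\dim_{[g]}\Hom(C,Y)\le4.
\end{equation}

Let $I$ be an irreducible component of $\Hom(C,Y)$ through $[g]$. For $g'\in I$, the curve $g'(C_1)$ has $F$-degree zero, so it lies in a fiber. This defines a morphism $I\to\PP^1$. If it were nonconstant, every classical neighborhood of $[g]$ would map onto a neighborhood of $b$. The classes $g'_*[C_1]$ are the parallel transports of $[R]$, so we would get $[R]\in N_b$. Hence $g'(C_1)\subset Y_b$ for all $g'\in I$.

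Since $Y_b$ is not uniruled, $g'(C_1)=R$. Comparing degrees, $C_1\to R$ is birational. The map $g'|_{C_0}$ has $F$-degree one and $H$-degree $d_0$, so it is a reparametrization of some $\sigma'\in M$. The node maps to $\sigma'(b)$, and so $\sigma'\in\ev_b^{-1}(R)$. Up to $\Aut(C)$, the map $g'$ is determined by $\sigma'$ and a point of $\widetilde R$ over $\sigma'(b)$. Thus $I$ lies in finitely many orbits of the four-dimensional group $\Aut(C)$. This proves \eqref{eq:upper}.

Let $\mathcal C\to\mathbb A^1$ be the blowup of $\PP^1\times\mathbb A^1$ at $(b,0)$, and identify its central fiber with $C$. Put $\mathcal H=\Hom_{\mathbb A^1}(\mathcal C,Y\times\mathbb A^1)$. Then
\begin{equation}\label{eq:lower}
\dim_{[g]}\mathcal H\ge-K_Y\cdot g_*C+3\chi(\OO_C)+1=5.
\end{equation}
This is the usual estimate (\cite{Ko96}, \S\S I.2 and II.1), and we recall why the singularities of $Y$ do no harm. The cotangent complex of $Y$ is $\Omega_Y$, which is perfect of amplitude $[-1,0]$. The relative tangent and obstruction spaces at $[g]$ are $\Ext^j(Lg^*\Omega_Y,\OO_C)$ for $j=0,1$. Since $g^{-1}(\operatorname{Sing}Y)$ is finite, the local $\Ext^1$ sheaf has finite support, and the groups with $j\ge2$ vanish. By Riemann--Roch, the dimensions of the tangent and obstruction spaces differ by $-K_Y\cdot g_*C+3\chi(\OO_C)$. Adding the dimension of the base gives \eqref{eq:lower}.

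By \eqref{eq:upper} and \eqref{eq:lower}, some component of $\mathcal H$ through $[g]$ dominates $\mathbb A^1$. Choose a smooth connected pointed curve $(D,0)\to(\mathcal H,[g])$ such that $D\setminus\{0\}$ lies over $\mathbb A^1\setminus\{0\}$. We get a morphism
\[
G\colon\mathcal C_D=\mathcal C\times_{\mathbb A^1}D\to Y.
\]
For $s\ne0$, the map $G_s\colon\PP^1\to Y$ has $F$-degree one, so it is a reparametrization of a section $\sigma_s$. Property (1) holds because the flat map $\mathcal C_D\to D$ is open.

For (2), a lift of $\sigma_s$ is a section of $Y'\to\PP^1$ of fixed degree with respect to the pullback of $H$, which is ample. So the lifts are parametrized by a scheme of finite type over $D\setminus\{0\}$. If it has infinite image, it is dominant. Then there are a finite cover $D'\to D$ by a smooth connected curve and a rational map $\mathcal C_{D'}\dashrightarrow Y'$ lifting $G$. The surface $\mathcal C_{D'}$ is normal and $Y'\to Y$ is finite, so this map is a morphism. Its restriction to a copy of $C_1$ over $0$ is the required lift.
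\end{proof}

We now look for fibers containing many curves to which Proposition \ref{prop:smooth} applies. The first half of the next proof is the density argument of Green and Oguiso (see \cite{Og03}), applied to isotropic classes.

\begin{proposition}\label{prop:fibers}
There is a subset $\Sigma\subset U$, dense in the classical topology, with the following property. For $b\in\Sigma$ and nonzero classes $v_1,\dots,v_m\in N_b$, the surface $Y_b$ has an elliptic fibration whose fiber class $e$ satisfies
\[
e\notin N_b\qquad\text{and}\qquad e\cdot v_j\ne0\ \text{ for all } j.
\]
\end{proposition}

\begin{proof}
Let $\Delta$ be a small disc with closure in $U$. Trivialize the local system $R^2f_*\ZZ$ near $\overline\Delta$, and let $\omega(b)$ be a holomorphic generator of $H^{2,0}(Y_b)$.

Since $S$ is not isotrivial, the derivative $\omega'(b_0)$ has nonzero $(1,1)$-part for all but finitely many $b_0\in\Delta$. The space $H^{1,1}(Y_{b_0},\RR)$ has signature $(1,19)$, so it is spanned by isotropic vectors. For such a point $b_0$, choose an isotropic vector $x$ in this space with $x\cdot\omega'(b_0)\ne0$. Then $b\mapsto x\cdot\omega(b)$ has a simple zero at $b_0$.

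The K3 lattice represents zero, so its rational isotropic vectors are dense among its real ones. Let $x'$ be a rational isotropic vector close to $x$. By Rouch\'e's theorem, $x'\cdot\omega$ has a simple zero $b$ close to $b_0$. A multiple of $x'$ then lies in $\NS(Y_b)\setminus N_b$. A K3 surface with a nonzero isotropic divisor class has an elliptic fibration (\cite{Hu16}, Chapter 11, \S1). Hence the set
\[
\Sigma_0=\{b\in U : \NS(Y_b)\ne N_b \text{ and } Y_b \text{ has an elliptic fibration}\}
\]
is dense.

Let $\Sigma$ consist of the $b\in\Sigma_0$ for which $\NS(Y_b)$ is not in the set $\mathcal N$ of Theorem \ref{thm:Nikulin}. To see that $\Sigma$ is dense, we show that $(\Sigma_0\setminus\Sigma)\cap\Delta$ is finite. For $b$ in this set, the negative definite lattice $h^\perp\subset\NS(Y_b)$ has bounded rank and discriminant. It is therefore generated by vectors $v$ with $-v^2\le c$, where $c$ is independent of $b$. One of these vectors is not in $N_b$, since $N_b$ is a proper primitive sublattice containing $h$. The square of its Hodge norm at $b$ is $-v^2$. The Hodge norms over $\overline\Delta$ are uniformly equivalent, so only finitely many flat classes $v$ occur. For each of them, $v\cdot\omega$ is not identically zero, and so has finitely many zeros in $\overline\Delta$. This proves the finiteness.

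Let $b\in\Sigma$, and let $e_0$ be the fiber class of an elliptic fibration on $Y_b$. If $\NS(Y_b)$ has rank two, then $N_b\otimes\QQ=\QQ h$, and we can take $e=e_0$.

Suppose that the rank is at least three, and that no class in the orbit $\Aut(Y_b)\cdot e_0$ has the required properties. Then the orbit lies in the union of the proper subspaces $N_b\otimes\QQ$ and $v_j^\perp$ of $\NS(Y_b)\otimes\QQ$. Take the smallest finite union of subspaces containing the orbit. Its maximal subspaces are permuted by $\Aut(Y_b)$. So a subgroup of finite index preserves a nonzero proper subspace $V$.

If $V$ is degenerate, its radical is an invariant line, whose primitive generator is fixed up to sign. Otherwise one of $V$ and $V^\perp$ is negative definite, and its integral vectors have finite orbits. Both cases contradict Theorem \ref{thm:Nikulin}.
\end{proof}

The next lemma is essentially known. Non-torsion rational multisections come from Bogomolov and Tschinkel \cite{BT00}, and density in the classical topology from Chen and Lewis \cite{CL13} and Baltes \cite{Ba23}. We prove the form we need, in which all the curves have a common source.

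\begin{lemma}\label{lem:translates}
Let $p\colon X\to\PP^1$ be an elliptic fibration on a complex projective K3 surface. There are a finite morphism $q\colon P\to\PP^1$ with $P\cong\PP^1$, and pairwise distinct morphisms $g_n\colon P\to X$ $(n\ge0)$ with $p\circ g_n=q$, such that $\bigcup_{n\ge n_0}g_n(P)$ is dense in the classical topology for every $n_0$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the generic fiber of $p$, a curve over $L_0=\CC(\PP^1)$, and let $J$ be its Jacobian. A divisor $A$ of degree $d>0$ on $\mathcal E$ gives a finite morphism $\psi\colon\mathcal E\to J$, $x\mapsto dx-A$. Say that a closed point has genus zero if its residue field is a rational function field over $\CC$. By Theorem \ref{thm:CGL}, $\mathcal E$ has infinitely many such points. By L\"uroth's theorem their images in $J$ have genus zero too.

Only finitely many torsion points of $J$ have genus zero. Indeed, if the $j$-invariant is nonconstant, such a point of order $m$ gives a nonconstant map $\PP^1\to X_1(m)$, and so $m\le12$. If the $j$-invariant is constant, then $J$ is the twist of a complex elliptic curve $E$ by an embedding $\operatorname{Gal}(L_1/L_0)\subset\Aut(E,0)$. All but finitely many torsion points of $E$ have trivial stabilizer, and they give points of $J$ with residue field $L_1$. This field is not rational. Otherwise $E\times\PP^1$ would dominate the Jacobian fibration of $p$, which is a K3 surface (\cite{Hu16}, Chapter 11, \S4).

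So there is a point $x\in\mathcal E$ with residue field $L=\CC(P)$, $P\cong\PP^1$, such that $\delta=\psi(x)\in J(L)$ has infinite order. Let $g_n$ be the morphism given by $x+n\delta\in\mathcal E(L)$.

Let $P^0\subset P$ be the preimage of the set of regular values of $p$. Over a disc in $P^0$, write the Jacobian of the fiber as $\CC/(\ZZ+\ZZ\tau)$. Lift $\delta$ to a holomorphic function $z=\xi_1+\xi_2\tau$, where $\xi_1,\xi_2$ are real-valued and real analytic. We claim that no nontrivial integral combination of $\xi_1$ and $\xi_2$ is constant.

If one is, we may change the basis of the lattice so that $\xi_2$ is constant. Then $\xi_1=z-\xi_2\tau$ is real and holomorphic, so it is constant as well. By analytic continuation, $\delta$ is a flat section of the family of real tori over $P^0$. As $\delta$ has infinite order, the monodromy fixes a subtorus of positive dimension pointwise. By the theorem of the fixed part (\cite{De71}, \S4.1), the monodromy invariants in $H^1$ form a constant sub-Hodge structure. It is nonzero, so it is all of $H^1$. Thus $\mathcal E_L\cong J_L$ is a constant curve $E'\otimes_\CC L$. Then $E'\times P$ dominates $X$, which is impossible. This proves the claim.

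By Baire's theorem, the numbers $1,\xi_1(s),\xi_2(s)$ are linearly independent over $\QQ$ for a dense set of $s\in P^0$. For these $s$, Kronecker's theorem shows that $\{g_n(s):n\ge n_0\}$ is dense in the fiber $p^{-1}(q(s))$. The union of these fibers is dense in $X$.
\end{proof}

Now fix covers $\pi_i\colon S_i\to S$ as in Definition \ref{def:thin}. Let $Y_i\to Y$ be the normalization of $Y$ in the function field of $S_i$. After shrinking $U$, we may assume that for $b\in U$ each fiber $Y_{i,b}$ is normal and irreducible, of degree at least two over $Y_b$.

By purity, the branch locus of $Y_i\to Y$ in $f^{-1}(U)$ is a divisor $B_i$. Shrinking $U$ again, we may assume that $B_i$ contains no fiber. Since \'etaleness can be checked on fibers, $B_i\cap Y_b$ is the branch locus of $Y_{i,b}\to Y_b$. It is nonempty, because $Y_b$ is simply connected. So $\beta_{i,b}=[B_i]|_{Y_b}$ is a nonzero effective class in $N_b$.

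To avoid the covers we use an elliptic fibration transverse to their branch curves, as in \cite{CZ17} and \cite{GM23}. Here the fibration exists only on a special fiber.

\begin{proposition}\label{prop:curves}
Let $b\in\Sigma$. Consider the rational curves $R\subset Y_b$ such that
\begin{enumerate}
\item $[R]\notin N_b$ and $R\cdot\gamma_b>0$; and
\item the normalization $\widetilde R\to Y$ lifts to none of the $Y_i$.
\end{enumerate}
Their union is dense in $Y_b$ for the classical topology.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:fibers}, there is an elliptic fibration $p\colon Y_b\to\PP^1$ whose fiber class $e$ is not in $N_b$, and is orthogonal neither to $\gamma_b$ nor to any $\beta_{i,b}$. Since $e$ is nef, $e\cdot\gamma_b>0$ and $e\cdot\beta_{i,b}>0$. Take $q$ and $g_n$ as in Lemma \ref{lem:translates}, keep the notation $\mathcal E$, $L_0$, $L$ of its proof, and put $R_n=g_n(P)$. It suffices to prove (1) and (2) for $R_n$ when $n$ is large.

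A given curve equals $R_n$ for only finitely many $n$, since its function field has only finitely many $L_0$-embeddings in $L$. Hence $h\cdot R_n\to\infty$. On the other hand,
\[
0<e\cdot R_n\le\deg q\qquad\text{and}\qquad R_n^2\ge-2.
\]
By the Hodge index theorem, the classes $[R_n]/(h\cdot R_n)$ are bounded. Any limit $x$ of them satisfies $x\cdot h=1$, $x\cdot e=0$ and $x^2\ge0$. The Hodge index theorem then forces $x=e/(h\cdot e)$. So
\[
\frac{[R_n]}{h\cdot R_n}\longrightarrow\frac{e}{h\cdot e}.
\]
As $e\notin N_b\otimes\RR$ and $e\cdot\gamma_b>0$, this gives (1) for large $n$.

For (2), fix $i$ and let $\mathcal E'$ be the generic fiber of the composite $Y_{i,b}\to Y_b\xrightarrow{p}\PP^1$. It is a smooth integral projective curve over $L_0$. Since $e\cdot\beta_{i,b}>0$, the cover $\mathcal E'\to\mathcal E$ is ramified. The geometric components of $\mathcal E'$ are Galois conjugate, so all of them are ramified over $\mathcal E$, and all have genus at least two.

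If $\widetilde R_n$ lifts to $Y_i$, then so does $g_n$. Suppose that this happens for infinitely many $n$. Then some connected component of $\mathcal E'_L$ has infinitely many $L$-points. It is geometrically connected, so by Theorem \ref{thm:Mordell} it has the form $C_0\otimes_\CC L$. Then $C_0\times P$ dominates $Y_b$, which is impossible because $P\cong\PP^1$.
\end{proof}

We can now prove the second assertion of the main theorem, and deduce the first from it.

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
Choose $W$ and $\pi_i$ for $\mathcal T$ as in Definition \ref{def:thin}, and choose $U$ as above. Let $O\subset Y(\CC)$ be a nonempty classical open set. We may shrink $O$ so that it lies over $U$ and is disjoint from the closure $\overline W\subset Y$.

The open set $f(O)$ contains a point $b\in\Sigma$. By Proposition \ref{prop:curves}, some rational curve $R\subset Y_b$ with properties (1) and (2) of that proposition meets $O$. Apply Proposition \ref{prop:smooth} to $R$. For $s\neq0$ sufficiently close to $0$, the section $\sigma_s$ meets $O$ and lifts to none of the $Y_i$. Since it meets $O$, it is not contained in $\overline W$. So $\sigma_s\notin\mathcal T$.
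\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
Let $k$ be arbitrary, and let $W$ and $\pi_i$ be as in Definition \ref{def:thin}. The data $f$, $H$, $\overline W$ and $Y_i\to Y$ are defined over a countable algebraically closed subfield $k_0\subset k$, which we embed in $\CC$. All our hypotheses are unaffected by extension of an algebraically closed ground field.

Let $M_d$ be the $k_0$-scheme of sections of $H$-degree $d$. The sections contained in $\overline W$ form a closed subset. Those lifting to $Y_i$ form the image of a scheme of finite type, namely the scheme of sections of $Y_i\to\PP^1$ of degree $d$. The remaining sections therefore form a constructible subset $M_d^\circ$, whose formation commutes with extension of $k_0$. By part (2), some $M_d^\circ$ has a $\CC$-point. It then has a $k$-point, which is an element of $S(K)$ outside $W(K)\cup\bigcup_i\pi_i(S_i(K))$.
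\end{proof}

\section{Examples}\label{sec:examples}

We first check the criteria for height one.

\begin{proof}[Proof of Proposition \ref{prop:criteria}]
Let $f\colon Y\to\PP^1$ be a relative minimal model of $S$. So $Y$ is projective, $\QQ$-factorial and terminal, $K_Y$ is $f$-nef, and the generic fiber is $S$. Since $K_S\sim0$, the divisor $K_Y$ is linearly equivalent to an integral vertical divisor. By Zariski's lemma, applied on a general very ample surface, that divisor is a rational combination of fibers.

Write the multiple fibers as $m_iG_i$, where the coefficients of $G_i$ have greatest common divisor one. Then
\[
K_Y\sim(\ell-2)F+\sum_i a_iG_i
\]
for integers $\ell$ and $0\le a_i<m_i$. It follows that $f_*\omega_{Y/\PP^1}\cong\OO(\ell)$. The degree of this bundle is at least the integral of the curvature of the Hodge metric \cite{Fu78}. This integral is positive, because the period map is nonconstant. So $\ell\ge1$. (For general $k$, descend to a countable subfield and embed it in $\CC$.)

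In case (2) there are no $G_i$, and uniruledness gives $\ell<2$. Hence $K_Y\sim-F$.

In case (1), take a common resolution $\widetilde X\to X$, $\mu\colon\widetilde X\to Y$. Let $C\subset X$ be the intersection of two general members of $|nA|$, with $n$ large. It avoids the base locus of the pencil and the locus over which $\widetilde X\to X$ is not an isomorphism, so we may regard it as a curve on $\widetilde X$. The divisor $K_{\widetilde X}-\mu^*K_Y$ is effective and does not contain $C$. Therefore
\[
\Big(\ell-1+\sum_i\frac{a_i}{m_i}\Big)(D\cdot C)=\mu^*(K_Y+F)\cdot C\le(K_X+D)\cdot C\le0.
\]
Since $D\cdot C>0$, we get $\ell=1$ and $a_i=0$ for all $i$. Again $K_Y\sim-F$.
\end{proof}

\begin{example}[Quartic surfaces]
Let $Q_0,Q_1$ be quartic forms in four variables over $k$ such that
\[
S=(Q_0+tQ_1=0)\subset\PP^3_K
\]
is smooth and not isotrivial. Then $S(K)$ is Zariski dense and not thin. The base curve and the special members of the pencil may be arbitrarily singular.

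For instance, let $Q_0$ define one of van Luijk's smooth quartics over $\QQ$ of geometric Picard rank one \cite{vL07}, and let $Q_1$ be the Fermat quartic, which has Picard rank $20$. The pencil has two smooth members of different Picard ranks, so it is not isotrivial. By specialization, $S$ has geometric Picard rank one. Thus $S$ is defined over $\QQ(t)$, has no elliptic fibration and only finitely many automorphisms, and $S(\overline{\QQ}(t))$ is not thin.

Non-thinness persists under finite extensions (\cite{Se08}, \S3.2). So such surfaces exist over the function field of every curve over $k$.
\end{example}

\begin{example}[Double planes]
For ternary sextic forms $g_0,g_1$, the equation $w^2=g_0+tg_1$ defines an anticanonical pencil on $\PP(1,1,1,3)$. Corollary \ref{cor} applies whenever the generic sextic has at worst simple singularities.
\end{example}

\begin{example}[Fano 3-folds and hyperplane sections]
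Corollary \ref{cor} applies to every anticanonical pencil with smooth general member on a smooth Fano 3-fold. Similarly, let $X\subset\PP^N$ be a normal 3-fold whose general hyperplane section $D$ is a K3 surface. Then $(K_X+D)\cdot D^2=0$ by adjunction. So Theorem \ref{thm:main} applies to every non-isotrivial pencil of hyperplane sections whose general member is a K3 surface. After normalization, this includes all non-isotrivial pencils of K3 surfaces in the sense of \cite{HT08}.
\end{example}

\begin{remark}
Theorem \ref{thm:main} cannot be improved to weak approximation over $\CC(t)$. On a resolution of $Y$, a general member of a covering family of sections would be free, and so would have anticanonical degree at least two. But its anticanonical degree is at most one, since $Y$ is terminal and $K_Y\sim-F$. So the sections lie in countably many surfaces dominating $\PP^1$, and a very general point of a smooth fiber lies on no section.
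\end{remark}

\begin{remark}\label{rem:limits}
If $K_Y\sim(\ell-2)F$, the expected dimension of the space of sections is $2-\ell$. Our argument needs this number to be positive. It gives no information when $\ell\ge2$, unless the family is obtained by base change from one of height one.
\end{remark}

\end{document}
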